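\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\I}{{\rm i}}
\newcommand{\Bl}{\mathcal{B}}

\begin{document}

\title[Strong Szeg\H{o} theorem on Weil-Petersson curves]
{The strong Szeg\H{o} theorem on Weil-Petersson curves and the threshold $\beta=4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Coulomb gas on a Jordan curve at inverse temperature $\beta$. For $0<\beta<4$ we prove the strong Szeg\H{o} asymptotic formula, including the constant term of the partition function, for every Weil-Petersson quasicircle and every symbol in $H^{1/2}$. For real symbols both conditions are necessary. The case $\beta=2$ proves a conjecture of Johansson. For $\beta\ge 4$ the statement is false, and we show that the critical Sobolev exponent, for the curve as well as for the symbol, is $1-2/\beta$.
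\end{abstract}

\maketitle

\section{Introduction and results}\label{sect1}
\subsection{Definitions and results}
For a rectifiable Jordan curve $\gamma$, a function $g:\gamma\to\C$ and $\beta>0$, put
\begin{equation*}
D_{n,\beta}[e^g]=\frac 1{n!}\int_{\gamma^n}\prod_{j<l}|\zeta_j-\zeta_l|^\beta\prod_{j=1}^n e^{g(\zeta_j)}\,|d\zeta_j|.
\end{equation*}
When $\beta=2$ this is the generalized Toeplitz determinant $\det(\int_\gamma\zeta^j\bar\zeta^ke^{g}|d\zeta|)_{0\le j,k<n}$. We write $Z_{n,\beta}(\gamma)=D_{n,\beta}[1]$ for the partition function. For the unit circle it is explicit,
\[
Z_{n,\beta}(\T)=\frac{(2\pi)^n}{n!}\frac{\Gamma(1+\beta n/2)}{\Gamma(1+\beta/2)^{n}}.
\]

We follow the notation of \cite{Jo2}. Let $\capa(\gamma)\phi$, with $\phi(z)=z+O(1)$, map $|z|>1$ conformally onto the exterior of $\gamma$, and expand
\begin{equation}\label{grunsky}
\log\frac{\phi(\zeta)-\phi(z)}{\zeta-z}=-\sum_{k,\ell\ge1}a_{k\ell}\zeta^{-k}z^{-\ell},\qquad \log\phi'(z)=-\sum_{k\ge 2}d_kz^{-k},\qquad d_1=0.
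\end{equation}
The \emph{Grunsky operator} is $B=(\sqrt{k\ell}\,a_{k\ell})_{k,\ell\ge1}$. It is a contraction on $\ell^2$, and $\|B\|<1$ exactly when $\gamma$ is a quasicircle, \cite[Sec. 9.4]{Po}. For a quasicircle the following conditions are equivalent, see \cite{TT}, \cite{Bi}:
\begin{itemize}
\item $\sum k|d_k|^2<\infty$;
\item $B$ is a Hilbert-Schmidt operator;
\item $\phi$ has a quasiconformal extension to the unit disc $\D$ whose Beltrami coefficient $\mu$ satisfies $\int_\D|\mu|^2(1-|z|^2)^{-2}dA<\infty$.
\end{itemize}
Such curves are called \emph{Weil-Petersson quasicircles}. They are rectifiable but need not be $C^1$, and $-\log\det(I-B^*B)$ is a multiple of their Loewner energy, \cite{Wa}.

Assume that $g_\phi(\theta)=g(\capa(\gamma)\phi(e^{\I\theta}))$ is integrable, with Fourier series $a_0/2+\sum(a_k\cos k\theta+b_k\sin k\theta)$. Set
\begin{equation*}
K=\begin{pmatrix}\re B&\im B\\ \im B&-\re B\end{pmatrix},\qquad
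\mathbf g_\beta=\begin{pmatrix}\big(\frac12\sqrt k\,[a_k+(\frac\beta2-1)\re d_k]\big)_{k\ge1}\\[2pt] \big(\frac12\sqrt k\,[b_k+(\frac\beta2-1)\im d_k]\big)_{k\ge1}\end{pmatrix},
\end{equation*}
with real and imaginary parts taken entrywise, and consider the normalized quantity
\begin{equation*}
R_n=\frac{e^{-na_0/2}\,D_{n,\beta}[e^g]}{Z_{n,\beta}(\T)\capa(\gamma)^{\beta n(n-1)/2+n}}.
\end{equation*}
Let $H^s$ be the Sobolev space on the circle, with seminorm $|f|_s^2=\sum_{k\in\Z}|k|^{2s}|\hat f_k|^2$.

\begin{theorem}\label{thm:main}
Let $\gamma$ be a Weil-Petersson quasicircle. If $0<\beta<4$ and $g_\phi\in H^{1/2}$, then
\begin{equation}\label{main}
\lim_{n\to\infty}R_n=\frac1{\sqrt{\det(I-B^*B)}}\exp\Big(\frac2\beta\,\mathbf g_\beta^t(I+K)^{-1}\mathbf g_\beta\Big).
\end{equation}
If $\beta\ge4$, then \eqref{main} holds provided that $\log|\phi'|$ and $g_\phi$ belong to $H^s$ for some $s>1-2/\beta$.
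\end{theorem}

The determinant in \eqref{main} equals $\det(I+K)$ when $K$ is trace class. Replacing $g$ by $tg$ gives a central limit theorem for linear statistics under the same assumptions. The theorem is proved in Sections \ref{sect2}--\ref{sect5}, and Subsection \ref{sect1.3} shows that its hypotheses are sharp.

\subsection{Discussion}
For $\beta=2$, Johansson \cite{Jo2} proved \eqref{main} for $C^{5+\alpha}$ curves and $g_\phi\in H^{1/2}$, and for all Weil-Petersson quasicircles when $g=0$. He conjectured that the Weil-Petersson condition suffices for general $g$, and that the formula holds for other $\beta$. Courteaut and Johansson \cite{CJ} proved the latter conjecture for sufficiently smooth data. Johansson and Wolfs \cite{JW} included an external potential, which we do not consider. They assume $\gamma\in C^{11,\alpha}$ for the partition function, and $\gamma\in C^{7,\alpha}$, $g\in C^{4,\alpha}$ for the quotient $D_{n,\beta}[e^g]/D_{n,\beta}[1]$, and they point to the optimal conditions as an open problem. For comparison, Theorem \ref{thm:main} covers $C^{2,\alpha}$ curves and Lipschitz symbols at every $\beta$.

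To our knowledge the theorem is new even for the circle when $\beta>2$. On the circle, Johansson's method \cite{Jo1} treats $g\in C^{1+\alpha}$ for all $\beta$. Gorbunov \cite{Go} obtained \eqref{main} for $g\in H^{1/2}$ and $\beta\le2$ from a Jack polynomial expansion. Lambert, using estimates of Jiang and Matsumoto \cite{JM}, found an $H^{1/2}$ counterexample at $\beta=4$ and conjectured that $H^{1/2}$ suffices only for $\beta\le2$; see \cite[Remark 1.3]{La} and the account in \cite{Go}. Theorem \ref{thm:main} shows that the true threshold is $\beta=4$.

The proof separates frequencies below and above $n$. Low frequencies are controlled by martingales in the matrix model of Killip and Nenciu \cite{KN}; the link between that model and the Gaussian field is due to Chhaibi and Najnudel \cite{CN}. At high frequencies a change of variables in the spirit of \cite{Jo1} reduces the curve to a linear statistic. We estimate this statistic by the complex translation method of McBryan and Spencer \cite{MS}, combined with a nearest neighbour summation of the type used for the two-component plasma, \cite{GP}. Each point at distance $d$ from the others contributes roughly $d^{-2/\beta}$, and this is square summable precisely when $\beta<4$.

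\subsection{Necessity of the conditions}\label{sect1.3}
The next theorem extends the characterization of Weil-Petersson quasicircles in \cite{Jo2} to all $\beta$ and to nonzero $g$.

\begin{theorem}\label{thm:nec}
Let $\beta>0$, let $\gamma$ be a rectifiable Jordan curve, and let $g_\phi$ be real and integrable. If $\liminf R_n<\infty$, then $\gamma$ is a Weil-Petersson quasicircle and $g_\phi\in H^{1/2}$.
\end{theorem}

Thus, for $\beta<4$ and real $g$, either \eqref{main} holds with a finite right side or $R_n\to\infty$. For $\beta\ge4$ this dichotomy breaks down.

\begin{theorem}\label{thm:fail}
Let $\beta=4$ and $s=1/2$, or $\beta>4$ and $1/2\le s<1-2/\beta$. Then $\limsup R_n=\infty$
\begin{itemize}
\item[(a)] for $\gamma=\T$ and some real, continuous $g\in H^s$;
\item[(b)] for $g=0$ and some $C^1$ Weil-Petersson quasicircle with $\log|\phi'|\in H^s$.
\end{itemize}
\end{theorem}

Part (a) with $\beta=4$ is essentially Lambert's example. Both theorems are proved in Section \ref{sect6}. The only case of the Sobolev scale that we leave undecided is the endpoint $s=1-2/\beta$ for $\beta>4$.

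\section{Proof of the main theorem}\label{sect2}
Here we reduce Theorem \ref{thm:main} to Lemma \ref{lem:key}. In Sections \ref{sect2}--\ref{sect5}, $s=1/2$ if $\beta<4$, and $s>1-2/\beta$ is the exponent of the theorem if $\beta\ge4$. We always take $n$ large, and the positive constants $c,C$ do not depend on $n$. For a random variable $V$ we use the norm
\[
\|V\|_\psi=\inf\{t>0:\E e^{|V|/t}\le2\}.
\]
A bound $\|V\|_\psi\le C$ is equivalent, up to the value of $C$, to $\|V\|_{L^p}\le Cp$ for all $p\ge1$, and also to $\PP(|V|>Cp)\le Ce^{-p}$ for all $p\ge1$.

We identify an analytic function $U=\sum_{k\ge1}u_kz^k/\sqrt k$ on $\D$ with the column vector $(u_k)$, so that $\|U\|^2=\sum|u_k|^2=\pi^{-1}\int_\D|U'|^2dA$. For a vector $h$ and a matrix $A$ we write $h(U)=h^tU$ and $A(U,V)=V^tAU$. Further, $P_m$ is the projection onto the first $m$ coordinates, $U^\rho(z)=U(\rho z)$, and $\|U\|_\Bl=\sup_{\D}(1-|z|^2)|U'(z)|$ is the Bloch seminorm. By the Schwarz-Pick lemma,
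\begin{equation}\label{bloch}
\|\log(1-tq)\|_\Bl\le2|t|\qquad\text{if $q:\D\to\D$ is analytic and $|t|\le1$.}
\end{equation}

Let $\E_n$ refer to the circular $\beta$-ensemble $z_j=e^{\I\theta_j}$, $1\le j\le n$, with density proportional to $\prod_{j<l}|z_j-z_l|^\beta$. Put
\[
S(f)=\sum_jf(\theta_j),\qquad p_k=\sum_j\bar z_j^{\,k},\qquad W(z)=-\sum_j\log(1-z\bar z_j).
\]
The coordinates of $W$ are $p_k/\sqrt k$. Let $G$ have independent, rotation invariant complex Gaussian coordinates with second absolute moment $2/\beta$. We use two known facts.

First, every joint moment of the coordinates of $W$ and their conjugates converges, as $n\to\infty$, to the corresponding moment for $G$, \cite{JM}.

Second, let $\eta,\alpha_0,\alpha_1,\dots$ be independent and rotation invariant, with $|\eta|=1$ and with $-\log(1-|\alpha_k|^2)$ exponentially distributed with mean $2/(\beta(k+1))$. Define $q_0=z$, $X_0=0$ and
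\begin{equation}\label{szego}
q_{k+1}=z\,\frac{q_k-\bar\alpha_k}{1-\alpha_kq_k},\qquad X_{k+1}=X_k-\log(1-\alpha_kq_k).
\end{equation}
This is the Szeg\H{o} recursion, with $e^{-X_k}=\Phi_k^*$ and $q_k=z\Phi_k/\Phi_k^*$. By \cite{KN}, with the coefficients in the reversed order used in \cite{KS}, we can realize $W$ as
\begin{equation*}
W=X+Y,\qquad X=X_{n-1},\qquad Y=-\log(1-\eta q_{n-1}).
\end{equation*}
By \eqref{bloch}, $\|Y\|_\Bl\le2$. In particular the $k$th coordinate of $Y$ is $O(\sqrt k)$.

\begin{lemma}\label{lem:dom}
If $\Psi$ is a holomorphic polynomial in finitely many coordinates, then $\E|\Psi(X)|^2\le\E|\Psi(G)|^2$. Consequently, for $h\in\ell^2$ and for positive trace class $T$ with $\|T\|<\beta/2$,
\begin{equation}\label{subg}
\E e^{2\re h(X)}\le e^{2\|h\|^2/\beta},\qquad \E e^{\langle TX,X\rangle}\le\det(I-2T/\beta)^{-1}.
\end{equation}
Moreover, $\Lambda_r(\theta)=(1-r^2)|W'(re^{\I\theta})|$ satisfies, uniformly in $0<r<1$,
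\begin{equation}\label{local}
\|\Lambda_r(\theta)^2\|_\psi\le C,\qquad \E_ne^{\int w\Lambda_r^2\,d\theta}\le e^{C\int w\,d\theta}\quad\text{if }0\le w(\theta)\le\frac c{1-r}.
\end{equation}
\end{lemma}

\begin{proof}
Given $\alpha_0,\dots,\alpha_{k-1}$, the variable $\Psi(X_{k+1})$ is a polynomial in $\alpha_k$ with constant term $\Psi(X_k)$. Hence $\Psi(X_k)$ is a martingale. The same applies to the step involving $\eta$, so $\E|\Psi(X)|^2\le\E_N|\Psi(W)|^2$ for all $N\ge n$. Now let $N\to\infty$.

The first bound in \eqref{subg} follows by applying this to Taylor polynomials of $e^{h(X)}$ and using Fatou's lemma. The second follows by averaging over a complex Gaussian $h$ with covariance $T$. Its right side is at most $e^{C\operatorname{tr}T}$ when $\|T\|\le\beta/4$.

Finally, $\Lambda_r\le2+(1-r^2)|X'|$, and $U\mapsto(1-r^2)U'(re^{\I\theta})$ is a functional of norm one. Thus the quadratic form $(1-r^2)^2\int w|U'(re^{\I\theta})|^2d\theta$ has trace $\int w$. By Parseval's formula its norm is at most $2\pi(1-r^2)\|w\|_\infty$. This gives \eqref{local}.
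\end{proof}

Let $\mathcal P_r$ be the Poisson kernel, normalized to have mean one. Since
\begin{equation}\label{herglotz}
\sum_j\frac{z_j+\zeta}{z_j-\zeta}=n+2\zeta W'(\zeta),\qquad\text{we have}\qquad N_r(\theta):=\sum_j\mathcal P_r(\theta-\theta_j)\le n+\frac{2\Lambda_r(\theta)}{1-r}.
\end{equation}

For $U=(u_k)$ let $\mathbf x=((\re u_k)_k,(-\im u_k)_k)^t$, and define
\[
\Xi(U)=-\tfrac\beta2\re B(U,U)+2\mathbf g_\beta^t\mathbf x=-\tfrac\beta2\mathbf x^tK\mathbf x+2\mathbf g_\beta^t\mathbf x .
\]
By \eqref{grunsky}, for $0<\rho<1$,
\begin{equation}\label{Xi}
e^{\Xi(W^\rho)}=\prod_{j<l}\left|\frac{\phi(z_j/\rho)-\phi(z_l/\rho)}{(z_j-z_l)/\rho}\right|^\beta\prod_j|\phi'(z_j/\rho)|\,e^{\mathcal P_\rho*g_\phi(\theta_j)-a_0/2}.
\end{equation}
Hence $\Xi(W^\rho)$ has an almost sure limit $\Xi_1$ as $\rho\to1$. Parametrizing $\gamma$ by $\capa(\gamma)\phi$ shows that $R_n=\E_ne^{\Xi_1}$.

Let $B^\rho,K^\rho,\mathbf g_\beta^\rho$ be obtained from $B,K,\mathbf g_\beta$ by inserting a factor $\rho^k$ for each index $k$. The eigenvalues of $K^\rho$ are plus and minus the singular values of $B^\rho$, \cite[Sec. 2]{Jo2}. For $t>0$ with $t\|B^\rho\|<1$, a Gaussian integration therefore gives
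\begin{equation}\label{gauss}
\E e^{t\Xi(G^\rho)}=\det\big(I-t^2(B^\rho)^*B^\rho\big)^{-1/2}\exp\Big(\frac{2t^2}\beta(\mathbf g_\beta^\rho)^t(I+tK^\rho)^{-1}\mathbf g_\beta^\rho\Big).
\end{equation}
The $k$th coordinate of $W$ has second moment $O(k)$, uniformly in $n$. So for fixed $\rho<1$, $W^\rho\to G^\rho$ in distribution in $\ell^2$, and $\Xi(W^\rho)\to\Xi(G^\rho)$ in distribution. Everything so far is valid for any rectifiable $\gamma$ and integrable $g_\phi$.

\begin{lemma}\label{lem:key}
Under the assumptions of Theorem \ref{thm:main}, $\|\Xi(W^{\rho'})-\Xi(W^\rho)\|_\psi\to0$ as $\rho\to1$, uniformly in $n$ and in $\rho'\in(\rho,1)$.
\end{lemma}

Assume this lemma. Choose $\kappa\in(\|B\|,1)$ and $t>1$ with $t\kappa<1$. Since $\|Y^\rho\|\le C_\rho$, we have $\re\Xi(W^\rho)\le\frac\beta2\kappa\|X^\rho\|^2+C_\rho$. By \eqref{subg}, $e^{t\re\Xi(W^\rho)}$ is then uniformly integrable for fixed $\rho$. It follows that
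\[
\E_ne^{\Xi(W^\rho)}\to\E e^{\Xi(G^\rho)},\qquad \E_ne^{t\re\Xi(W^\rho)}\to\E e^{t\re\Xi(G^\rho)}.
\]
By \eqref{gauss}, applied with $\re g$, the last limit is bounded uniformly in $\rho$. H\"older's inequality gives
\[
\big|R_n-\E_ne^{\Xi(W^\rho)}\big|\le\big\|e^{\Xi(W^\rho)}\big\|_{L^t}\big\|e^{|\Xi_1-\Xi(W^\rho)|}-1\big\|_{L^{t/(t-1)}}.
\]
By Lemma \ref{lem:key} and Fatou's lemma, the last factor tends to $0$ as $\rho\to1$, uniformly in $n$. Let first $n\to\infty$ and then $\rho\to1$. Since $B^\rho\to B$ in Hilbert-Schmidt norm and $\mathbf g_\beta^\rho\to\mathbf g_\beta$ in $\ell^2$, formula \eqref{gauss} with $t=1$ yields \eqref{main}. \qed

\section{Proof of Lemma \ref{lem:key}}\label{sect3}
For a sequence $v=(v_m)_{m\ge2}$ let $H_v=(\sqrt{k\ell}\,v_{k+\ell})_{k,\ell\ge1}$, so that
\[
H_v(W,W)=\sum_mv_m\sum_{k+\ell=m}p_kp_\ell.
\]
Write $|v|_a^2=\sum m^{2a}|v_m|^2$. The following two propositions are proved in Sections \ref{sect4} and \ref{sect5}.

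\begin{proposition}\label{prop:low}
Let $\beta>0$ and $\epsilon\in(0,1)$.
\begin{itemize}
\item[(a)] If $\hat f$ is supported in $1\le|k|\le(1-\epsilon)n$, then $\|S(f)\|_\psi\le C_\epsilon|f|_{1/2}$.
\item[(b)] If $v$ is supported in $m\le n/8$, then $\|H_v(W,W)\|_\psi\le C|v|_{3/2}$.
\end{itemize}
\end{proposition}

\begin{proposition}\label{prop:high}
Let $\beta>0$ and $0<\sigma<\min(1,2/\beta)$, and put $\Sigma_n^2=\sum_{d=1}^nd^{-2\sigma}$. There are $\epsilon>0$ and $C$ such that, if $m\ge(1-\epsilon)n$ and $\hat f$ is supported in $m\le|k|\le2m$, then
\[
\|S(f)\|_\psi\le\frac{C\Sigma_n}{\log(2+m/n)}\,|f|_{1/2}.
\]
\end{proposition}

If $\beta<4$ we take $\sigma>1/2$, and if $\beta\ge4$ we take $\sigma>1-s$. In both cases $\Sigma_n\le Cn^{s-1/2}$. Split the frequencies above $(1-\epsilon)n$ into dyadic blocks. The factors $1/\log(2+m/n)$ are square summable over these blocks, so the Cauchy-Schwarz inequality and Proposition \ref{prop:low}(a) give
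\begin{equation}\label{linear}
\|S(f)\|_\psi\le C|f|_s\qquad\text{for all smooth $f$ with mean zero.}
\end{equation}

To treat $H_v$ at high frequencies, define
\[
\mathcal D[h]=\frac\beta4\sum_{j\ne l}\cot\frac{\theta_j-\theta_l}2\,\big(h(\theta_j)-h(\theta_l)\big)+S(h').
\]
From $\frac{z+\zeta}{z-\zeta}(z^m-\zeta^m)=z^m+\zeta^m+2\sum_{k=1}^{m-1}z^k\zeta^{m-k}$ we get
\begin{equation}\label{ward}
\I\,\mathcal D[e^{-\I m\theta}]=\frac\beta2\sum_{k+\ell=m}p_kp_\ell+\Big(\frac\beta2n+\big(1-\frac\beta2\big)m\Big)p_m.
\end{equation}
From now on $I_x=[2\pi x/n,2\pi(x+1)/n)$, $x\in\Z/n\Z$, and $t_x$ is the midpoint of $I_x$. Distances in $\R/2\pi\Z$ and in $\Z/n\Z$ are written with absolute values.

\begin{lemma}\label{lem:change}
Let $\beta>0$. If $h$ is smooth and $\hat h_k=0$ for $|k|\le n/8$, then $\|\mathcal D[h]\|_\psi\le C|h|_{3/2}$.
\end{lemma}

\begin{proof}
We may assume that $h$ is real and that $|h|_{3/2}$ is a small constant. Put
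\[
\epsilon_x^2=n^3\int_{I_x}h^2+n\int_{I_x}(h')^2+\iint_{I_x\times I_x}\Big(\frac{h'(t)-h'(t')}{t-t'}\Big)^2dt\,dt'.
\]
The condition on $\hat h$ gives $\sum\epsilon_x^2\le C|h|_{3/2}^2$. On $I_x$ we have $|h|\le C\epsilon_x/n$, and both the mean and the BMO norm of $h'$ are $O(\epsilon_x)$. By the John-Nirenberg inequality,
\[
n\int_{I_x}(e^{h'}-1-h')\le C\epsilon_x^2.
\]
We can therefore choose $0\le\delta_x\le C\epsilon_x^2$ so that $\int_{I_x}e^{h'-\delta_x}=\int_{I_x}(1+h')$. Let $T$ be the circle homeomorphism which equals $\theta+h$ at the endpoints of the intervals and has $T'=e^{h'-\delta_x}$ on $I_x$. Then $T=\theta+h+\tilde h$, with $|\tilde h|\le C\epsilon_x^2/n$ on $I_x$. Changing variables by $T$ gives
\begin{equation}\label{cov}
\E_n\exp\Big(\frac\beta2\sum_{j\ne l}Q_{jl}+S(\log T')\Big)=1,\qquad Q_{jl}=\log\left|\frac{\sin\frac12(T(\theta_j)-T(\theta_l))}{\sin\frac12(\theta_j-\theta_l)}\right|.
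\end{equation}

Let $\theta_j\in I_x$ and $\theta_l\in I_y$, and let $u\in[-\pi,\pi]$ represent $\theta_j-\theta_l$. Write $\Delta h=h(\theta_j)-h(\theta_l)$, and similarly for $\tilde h$. If $|u|<1/n$, Jensen's inequality shows that the logarithm of the average of $T'$ between the two points is at least $\Delta h/u-\max(\delta_x,\delta_y)$. Hence
\[
Q_{jl}\ge\tfrac12\cot(u/2)\,\Delta h-C(\epsilon_x^2+\epsilon_y^2+n^{-2}).
\]
If $|u|\ge1/n$, then $|\Delta h+\Delta\tilde h|\le|u|/2$, and Taylor's formula gives
\[
Q_{jl}\ge\tfrac12\cot(u/2)\,(\Delta h+\Delta\tilde h)-C(\epsilon_x^2+\epsilon_y^2)/(nu)^2.
\]
Put $L_x=1+\Lambda_{1-1/n}(t_x)$. The real and imaginary parts of the identity in \eqref{herglotz}, at $\zeta=(1-1/n)e^{\I t_x}$, show that for $\theta\in I_x$
\[
\sum_l\frac1{1+n^2|\theta-\theta_l|^2}\le CL_x,\qquad\Big|\sum_{l:\,|\theta-\theta_l|\ge1/n}\cot\frac{\theta-\theta_l}2\Big|\le CnL_x.
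\]
In particular $I_x$ contains at most $CL_x$ points. The second bound controls the terms with $\tilde h$, and the first controls all other errors. Thus the exponent in \eqref{cov} is at least $\mathcal D[h]-\mathcal E$, where $\mathcal E=C\sum_x(\epsilon_x^2+n^{-2})L_x^2$. By \eqref{local}, $\|\mathcal E\|_\psi\le C$. Since $\E_ne^{\mathcal D[h]-\mathcal E}\le1$, H\"older's inequality gives $\E_ne^{c\mathcal D[h]}\le2$. The same holds for $-h$.
\end{proof}

For $m>n/8$ the coefficient of $p_m$ in \eqref{ward} is $O(m)$. So \eqref{linear}, \eqref{ward}, Lemma \ref{lem:change} and Proposition \ref{prop:low}(b) together give
\begin{equation}\label{hankel}
\|H_v(W,W)\|_\psi\le C|v|_{1+s}\qquad\text{for all rapidly decreasing $v$.}
\end{equation}

It remains to compare $B$ with a matrix $H_v$. For a matrix $A$ put $A^\Delta(z)=\sum\sqrt{k\ell}\,A_{k\ell}z^{k+\ell-2}$. Then $H_v^\Delta=\frac16\sum(m^3-m)v_mz^{m-2}$. If this function is integrable on $\D$, a computation on monomials shows that
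\begin{equation}\label{hankelint}
H_v(U,V)=\frac3\pi\int_\D H_v^\Delta(\bar z)(1-|z|^2)^2U'(z)V'(z)\,dA.
\end{equation}
For a measure $\nu$ on $\D$ let $\|U\|_\nu^2=\int(1-|z|^2)^2|U'|^2d\nu$. Call $A$ \emph{local} if there is a finite measure $\nu$ such that $|A(U,V)|\le\|U\|_\nu\|V\|_\nu$ for all $U,V$ analytic near $\overline\D$. Sums of local matrices are local.

\begin{lemma}\label{lem:grunsky}
If $\gamma$ is a Weil-Petersson quasicircle and $v_m=d_m/(m-1)$, then $B-H_v$ is local.
\end{lemma}

\begin{proof}
We use the classical expression of $B$ through the Beltrami equation. Let $\Phi$ be the quasiconformal extension of $\phi$ from Section \ref{sect1}, and let $\mathcal S$ be the Beurling transform. For a polynomial $U$ there is a linear combination $F$ of Faber polynomials with $F(\phi(z))=U(z)+(BU)(1/z)$, \cite[Sec. 3.1]{Po}. Then $F\circ\Phi-U$ is the Cauchy transform of $\varphi=\bar\partial(F\circ\Phi)$. This function is supported in $\overline\D$ and satisfies $\varphi=\mu U'+\mu\mathcal S\varphi$, so $\|\varphi\|_{L^2}\le C\|\mu U'\|_{L^2}$. Expanding the Cauchy transform at infinity gives
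\[
B(U,V)=\frac1\pi\int_\D\varphi V'\,dA=\frac1\pi\int_\D\mu U'V'\,dA+\frac1\pi\int_\D\mu V'\,\mathcal S\varphi\,dA.
\]
The first term on the right is $H_{\tilde v}(U,V)$ for some sequence $\tilde v$. The second is bounded by $C\|\mu U'\|_{L^2}\|\mu V'\|_{L^2}$. Thus $A=B-H_{\tilde v}$ is local, with $d\nu=C|\mu|^2(1-|z|^2)^{-2}dA$.

We have $A^\Delta(z)=A(k_z,k_z)$, where $k_z'(\zeta)=(1-z\zeta)^{-2}$. Hence $\int_\D|A^\Delta|\,dA\le\pi\nu(\D)$. Next, the mixed derivative of the left side of \eqref{grunsky} at $\zeta=z$ is one sixth of the Schwarzian derivative of $\phi$. This identity reads
\[
B^\Delta=H_v^\Delta+\frac1{12}\Big(\sum_m md_mz^{m-1}\Big)^2,
\]
and the last term is integrable because $\sum m|d_m|^2<\infty$. So $H_{\tilde v-v}^\Delta$ is integrable, and $H_{\tilde v-v}$ is local by \eqref{hankelint}. Finally, $B-H_v=A+H_{\tilde v-v}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
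The linear part of $\Xi(W^\rho)$ is $S(\mathcal P_\rho*f)$, where
\[
f=g_\phi-a_0/2+(1-\beta/2)\log|\phi'|\in H^s.
\]
Its contribution is controlled by \eqref{linear}. The sequence $v$ in Lemma \ref{lem:grunsky} has $|v|_{1+s}<\infty$, so the contribution of $H_v$ is controlled by \eqref{hankel}, applied to $((\rho')^m-\rho^m)v_m$.

The contribution of $B-H_v$ is at most $C\|W^{\rho'}-W^\rho\|_\nu\|W^{\rho'}+W^\rho\|_\nu$. For a random $U$ we have
\[
\big\|\,\|U\|_\nu^2\big\|_\psi\le\int\big\|(1-|z|^2)^2|U'(z)|^2\big\|_\psi\,d\nu(z).
\]
For $U=W^{\rho'}\pm W^\rho$ the integrand is bounded, by \eqref{local}. For the minus sign it is also at most $C_z(1-\rho)^2$, because $|U'(z)|\le(1-\rho)\sum k|p_k||z|^{k-1}$ and $\||p_k|^2\|_\psi\le Ck^2$. Dominated convergence finishes the proof.
\end{proof}

\section{Proof of Proposition \ref{prop:low}}\label{sect4}
We read the last $w\le(1-\epsilon)n$ coefficients in \eqref{szego} backwards. For $0\le j<w$ put $\omega_j=\alpha_{n-2-j}$ and $E_j=-\log(1-|\omega_j|^2)\ge|\omega_j|^2$. The $E_j$ are exponential with means at most $C/n$. Martingales will refer to the filtration $\mathcal G_j=\sigma(\eta,\omega_0,\dots,\omega_{j-1})$, and $\Delta M_j=M_{j+1}-M_j$.

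Let $M$ be a martingale in a Hilbert space, with $M_0=0$. By \cite[Sec. 3]{Pi}, for $\lambda>0$,
\[
\cosh(\lambda\|M_j\|)\prod_{i<j}\Big(1+\E\big[e^{\lambda\|\Delta M_i\|}-1-\lambda\|\Delta M_i\|\,\big|\,\mathcal G_i\big]\Big)^{-1}
\]
is a supermartingale. Let $A_j$ be adapted, $a>0$ and $p\ge1$. Markov's inequality then gives
\begin{align}
\PP\Big(\|M_w\|>C\sqrt{pa/n},\ \sum_jA_j^2\le a\Big)&\le2e^{-p}&&\text{if }\|\Delta M_j\|\le A_j(|\omega_j|+n^{-1/2}),\label{M1}\\
\PP(\|M_w\|>Cp)&\le2e^{-p}&&\text{if }\|\Delta M_j\|\le\sqrt n\,E_j.\label{M2}
\end{align}
In the first case the $i$th bracket is at most $e^{C\lambda^2A_i^2/n}$, and we take $\lambda=\sqrt{pn/a}$. In the second case it is $1+O(1/n)$ for $\lambda=1$.

For $t\in\{0,\eta\}$ define $r_j=r_j^{(t)}$ and $Z_j=Z_j^{(t)}$ by $r_0=t$, $Z_0=0$ and
\[
r_{j+1}=\frac{\omega_j+zr_j}{1+\bar\omega_jzr_j},\qquad Z_{j+1}=Z_j-\log(1+\bar\omega_jzr_j).
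\]
Then $|r_j|\le1$ on $\overline\D$, and $Z_j$ is a martingale with $\|\Delta Z_j\|_\Bl\le2|\omega_j|$. For $k=n-2-j$, the recursion \eqref{szego} gives
\[
(1-r_jq_{k+1})(1-\alpha_kq_k)=(1+\bar\omega_jzr_j)(1-r_{j+1}q_k).
\]
By induction,
\begin{equation}\label{glue}
X-\log(1-tq_{n-1})=X_k+Z_j^{(t)}-\log(1-r_j^{(t)}q_k),\qquad k=n-1-j.
\end{equation}
This identity is algebraic, so it remains true if the recursion is restarted from $q_k=0$. Doing so replaces $q_{n-1}$ by a map $\tilde q:\D\to\D$ with $\tilde q-q_{n-1}=O(z^{j+1})$. Consequently
\begin{equation}\label{Yj}
Y_j:=Z_j^{(\eta)}-Z_j^{(0)}=-\log(1-\eta\tilde q)\qquad\text{satisfies}\qquad\|Y_j\|_\Bl\le2,\quad P_jY_j=P_jY.
\end{equation}

\begin{lemma}\label{lem:bessel}
Let $h_j$ be a martingale in $\C^w$ with $\|h_j\|\le1$ and $\|\Delta h_j\|\le|\omega_j|$. Then for $t\in\{0,\eta\}$,
\[
\Big\|\sum_{j<w}h_j(\Delta Z^{(t)}_j)\Big\|_\psi\le C.
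\]
\end{lemma}

\begin{proof}
For $h\in\C^w$ we have $h(U)=\sum_{k\le w}h_k\sqrt k\,\hat U_k$. Bessel's inequality gives
\begin{equation}\label{bessel}
\sum_{i\ge0}|h(z^iU)|^2\le n\|h\|^2\|U\|_\infty^2.
\end{equation}
Put $c_j=zr_j$ and
\[
e_j=c_{j+1}-zc_j=z\,\frac{\omega_j-\bar\omega_jc_j^2}{1+\bar\omega_jc_j}.
\]
Then $\|e_j\|_\infty\le4|\omega_j|$ and $\E[e_j|\mathcal G_j]=-zc_j\E|\omega_j|^2$.

Consider the adapted process in $\C^w$
\[
V_i=\big(h_{i\wedge j}(z^{j-i\wedge j}c_{i\wedge j})\big)_{0\le j<w},\qquad 0\le i\le w.
\]
We have $V_w=(h_j(c_j))_j$, and $\|V_0\|\le\sqrt n$ by \eqref{bessel}. The $j$th component of $\Delta V_i$ vanishes for $j\le i$. For $j>i$ it equals
\[
(\Delta h_i)(z^{j-i}c_i)+h_i(z^{j-i-1}e_i)+(\Delta h_i)(z^{j-i-1}e_i).
\]
By \eqref{bessel}, $\|\Delta V_i\|\le C\sqrt n|\omega_i|$. The first term has conditional mean zero, so $\|\E[\Delta V_i|\mathcal G_i]\|\le C\sqrt n\,\E|\omega_i|^2\le C/\sqrt n$. The drift of $V$ is therefore at most $C\sqrt n$ in total. Applying \eqref{M1} to the martingale part, with $A_i=C\sqrt n$, we obtain
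\begin{equation}\label{square}
\PP\Big(\sum_j|h_j(c_j)|^2>Cpn\Big)\le2e^{-p}.
\end{equation}

Now write $\Delta Z_j=-\bar\omega_jc_j+\tilde Z_j$. Then $\tilde Z_j$ has conditional mean zero, and
\[
\|\tilde Z_j\|_\infty\le-\log(1-|\omega_j|)-|\omega_j|\le E_j.
\]
By \eqref{M1} with $A_j=|h_j(c_j)|$ and \eqref{square}, we have $|\sum\bar\omega_jh_j(c_j)|\le Cp$ outside an event of probability $4e^{-p}$. Since $|h_j(\tilde Z_j)|\le\sqrt nE_j$, the remaining sum is bounded by \eqref{M2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:low}]
(a) Take $w=\lfloor(1-\epsilon)n\rfloor$. It suffices to bound $\|h(W)\|_\psi$ for a unit vector $h\in\C^w$. By \eqref{Yj},
\[
h(W)=h(X)+h(Z_w^{(\eta)})-h(Z_w^{(0)}).
\]
Now apply \eqref{subg}, and Lemma \ref{lem:bessel} with $h_j=h$.

(b) Take $\ell=\lfloor n/8\rfloor$ and $w=2\ell$, and write $H=H_v$ and $Z_j=Z_j^{(0)}$. Only the first $\ell$ coordinates matter, so we project all vectors onto them. We have $\|H\|_{HS}\le|v|_{3/2}$. Also, \eqref{hankelint} and the Cauchy-Schwarz inequality give $\|HU\|\le C|v|_{3/2}\|U\|_\Bl$. After scaling we may thus assume
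\begin{equation}\label{Hnorm}
\|H\|_{HS}\le1,\qquad\|HU\|\le\|U\|_\Bl.
\end{equation}

We need two consequences of \eqref{glue} with $t=0$ and $j=w$. First, multiplying all $\omega_j$ by a common unimodular factor multiplies $r_w^{(0)}$ by that factor and leaves $Z_w$ unchanged. Averaging over the factor removes the logarithm in \eqref{glue}, and averaging over the earlier coefficients removes $X_k$. Thus $Z_w$ is a conditional expectation of $X$, and by Jensen's inequality it satisfies \eqref{subg}. Second, $r_w^{(0)}$ modulo $z^\ell$ depends only on $\omega_\ell,\dots,\omega_{w-1}$. So $P_\ell(X-Z_w)$ is independent of $\mathcal G_\ell$, whereas $P_\ell Y$ is $\mathcal G_\ell$-measurable by \eqref{Yj}.

Fix $p\ge1$, and let $\Pi$ be the spectral projection of $H^*H$ for $(1/p,\infty)$. Its rank is at most $p$, and
\[
\|H(I-\Pi)\|^2\le1/p,\qquad \|H(I-\Pi)U\|\le\|HU\|.
\]
With $U_j=2(I-\Pi)Z_j+Y_j$ we have
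\begin{equation}\label{four}
H(W,W)=H(X,X)+2H(X-Z_w,Y)+2H(\Pi Z_w,Y)+H(U_w,Y_w).
\end{equation}
We show that each term is at most $Cp$ in modulus outside an event of probability $Ce^{-p}$.

For the first term, Lemma \ref{lem:dom} and the moment bound for Gaussian quadratic forms give $\E|H(X,X)|^{2d}\le\E|H(G,G)|^{2d}\le(Cd)^{2d}$ for all integers $d\ge1$. For the second, condition on $\mathcal G_\ell$ and use $\|HY\|\le2$ together with \eqref{subg} for $X$ and for $Z_w$. The third is at most $4\|\Pi Z_w\|$, which is controlled by \eqref{subg} with $T=c\Pi$.

The last term in \eqref{four} equals
\begin{equation}\label{product}
\sum_j(HU_j)(\Delta Y_j)+\sum_j(HY_j)(\Delta U_j)+\sum_jH(\Delta U_j,\Delta Y_j).
\end{equation}
The first two sums are linear combinations of sums $\sum h_j(\Delta Z_j^{(t)})$, where $h_j$ is one of the martingales $HU_j$, $HY_j$, $(I-\Pi)^tHY_j$. By \eqref{Hnorm} all three have increments of norm at most $C|\omega_j|$, and by \eqref{Yj} the last two have norm at most $2$.

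The submartingale $\exp(cp\|H(I-\Pi)Z_j\|^2)$ has final expectation at most $e^{Cp}$, by \eqref{subg}. By Doob's inequality, $\max_j\|HU_j\|\le C$ outside an event of probability $e^{-p}$. We stop $HU_j$ when its norm first exceeds this constant. Lemma \ref{lem:bessel} then bounds the first two sums in \eqref{product}.

Each term of the third sum is a power series in $\bar\omega_j$ without constant term, so it has conditional mean zero. Its modulus is at most
\[
\|H\Delta U_j\|\,\sqrt n\,\|\Delta Y_j\|_\infty\le C\sqrt n\,|\omega_j|(|\omega_j|+E_j)\le C\sqrt nE_j.
\]
Hence \eqref{M2} applies, and the proof is complete.
\end{proof}

\section{Proof of Proposition \ref{prop:high}}\label{sect5}
We begin with an estimate for positive functions that uses no cancellation.

\begin{lemma}\label{lem:pos}
If $F\ge0$ and $n\int_{I_x}F\le A$ for every $x$, then
\[
\E_n\prod_j(1+F(\theta_j))\le\exp\Big(C_An\int F\Big).
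\]
\end{lemma}

\begin{proof}
Let $r=1-1/n$, and let $Q$ be a polynomial of degree less than $n$ with all zeros on $\T$. On $\T$ we have, by subharmonicity,
\[
|Q(z)|^\beta\le r^{-\beta n/2}|Q(rz)|^\beta\le C\,(\mathcal P_r*|Q|^\beta)(z).
\]
Hence $\int F|Q|^\beta\le C\int(\mathcal P_r*F)|Q|^\beta$. Using this in one variable at a time, we bound the expectation by
\[
\E_n\prod_j\big(1+C\,\mathcal P_r*F(\theta_j)\big)\le\E_n\exp\Big(C\int FN_r\Big).
\]
By Harnack's inequality we may replace $F$ here by the function $\bar F\le A$ of its averages over the intervals $I_x$, at the cost of increasing $C$. By \eqref{herglotz}, $CN_r\le n(C_A+c\Lambda_r^2/A)$, and \eqref{local} applies.
\end{proof}

We now prove the proposition in four steps. We may assume that $f$ is real. Put $J=m/n$, $\beta'=\max(\beta,2)$ and $\tau=4/\beta'\le2$, and choose $\epsilon\in(0,1/2)$ so that
\begin{equation}\label{eps}
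(1-\epsilon)\tau-\frac{(1+\epsilon)^3}{(1-\epsilon)^2}\,\frac{\beta'\tau^2}8\ge\sigma.
\end{equation}
This is possible because the left side equals $2/\beta'$ at $\epsilon=0$.

\subsection*{Step 1: localization}
Fix a smooth function $\varphi$ supported in $[1-\epsilon,3]$ and equal to $1$ on $[1,2]$. Let $\Theta(z)=\sum_k\varphi(k/m)e^{\I kz}$. By Poisson summation and the Paley-Wiener estimate,
\begin{equation}\label{PW}
|\Theta(\theta+\I y)|\le Cm(1+m|\theta|)^{-14}\exp\big(-(1-\epsilon)my_++3my_-\big),
\end{equation}
where $y_\pm=\max(\pm y,0)$. Define the trigonometric polynomials
\[
f_x^+(z)=\frac1{2\pi}\int_{I_x}f(t)\Theta(z-t)\,dt,\qquad f_x^-(z)=\overline{f_x^+(\bar z)}.
\]
Then $f=\sum_x(f_x^++f_x^-)$. Put $A_x^2=\sup_{I_x}f^2+m\int_{I_x}f^2$. Since $\sup_{I_x}f^2\le n\int_{I_x}f^2+2\int_{I_x}|ff'|$, we have
\begin{equation}\label{Ax}
\sum_xA_x^2\le Cm\int f^2\le C|f|_{1/2}^2.
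\end{equation}
Indices with $A_x=0$ can be ignored. Let
\[
g_x(\theta)=\frac1{A_x}\int_{I_x}\frac{m|f(t)|}{(1+m|\theta-t|)^2}\,dt.
\]

Fix $k\ge2$, indices $x_1,\dots,x_k$ and signs $\varsigma_1,\dots,\varsigma_k$. Let $k_x$ be the number of $i$ with $x_i=x$. Let $g_*$ be the sum of the $g_x$ with $k_x>0$. Since $|f|\le A_x$ on $I_x$ and $n\int_{I_x}|f|\le CJ^{-1/2}A_x$, we have
\[
g_*\le C,\qquad n\int g_*\le CJ^{-1/2}k,\qquad n\int_{I_y}g_*\le CJ^{-1/2}\quad\text{for all }y.
\]
Take $\lambda=c\log(2+J)$, with $c$ so small that $e^{\lambda g_*}-1\le CJ^{1/2}g_*$. Lemma \ref{lem:pos} then gives $\E_ne^{\lambda S(g_*)}\le C^k$. From $t^{k_x}\le k_x!(2/\lambda)^{k_x}e^{\lambda t/2}$ we obtain
\begin{equation}\label{localfactor}
\Big\|\prod_iS(g_{x_i})\Big\|_{L^2}\le(C/\lambda)^k\prod_xk_x!.
\end{equation}

Put $\ell_i=\max(1,\min_{i'\ne i}|x_i-x_{i'}|)$. In the next two steps we prove that
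\begin{equation}\label{moment}
\Big|\E_n\prod_{i=1}^kS(f_{x_i}^{\varsigma_i})\Big|\le(C/\lambda)^k\prod_xk_x!\prod_{i=1}^kA_{x_i}\ell_i^{-\sigma},
\end{equation}
with $C$ independent of $k$.

\subsection*{Step 2: complex translation}
Let $L$ be a large constant, to be chosen in Step 3, and let $r=1-L/n$. Define
\[
\chi_i(\theta)=\log_+\frac{\ell_i}{\max(1,n|\theta-t_{x_i}|)},\qquad\chi^0=\frac\tau m\sum_i\varsigma_i\chi_i,\qquad\chi=\mathcal P_r*\chi^0.
\]
Note that $\chi_i=0$ if $\ell_i=1$. The supports of two nonzero functions $\chi_i,\chi_{i'}$ are at distance at least $|x_i-x_{i'}|/n$. Hence $\varsigma_i\chi^0(t_{x_i})=(\tau/m)\log\ell_i$, and
\begin{equation}\label{loglip}
m|\chi^0(\theta)-\chi^0(\theta')|\le2\tau\log(1+n|\theta-\theta'|).
\end{equation}
Integrating against the Poisson kernel, we find
\[
m\varsigma_i\chi(\theta)\ge\tau\log\ell_i-2\tau\log(1+n|\theta-t_{x_i}|)-C_L.
\]
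The exponent in \eqref{PW} is a decreasing function of $my$ with slope at least $-3$, and $6\tau\le12$. Therefore
\begin{equation}\label{gain}
|f_{x_i}^{\varsigma_i}(\theta+\I\chi(\theta))|\le C\ell_i^{-(1-\epsilon)\tau}A_{x_i}g_{x_i}(\theta).
\end{equation}

For $\xi\in\C$, with $u=\theta-\theta'$ and $\delta=\chi(\theta)-\chi(\theta')$, put
\[
Q_\xi(\theta,\theta')=\frac{\sin\frac12(u+\I\xi\delta)}{\sin\frac12u}=\cosh\frac{\xi\delta}2+\I\cot\frac u2\sinh\frac{\xi\delta}2,\qquad
\mathcal J_\xi=\prod_{j<l}Q_\xi(\theta_j,\theta_l)^\beta\prod_j(1+\I\xi\chi'(\theta_j)).
\]
The function $Q_\xi$ is continuous on the torus, and $\re Q_\xi\ge1$ for real $\xi$. So
\[
\E_n\Big[\mathcal J_\xi\prod_iS\big(f_{x_i}^{\varsigma_i}(\cdot+\I\xi\chi)\big)\Big]
\]
is analytic in $\xi$ near $[0,1]$. For small imaginary $\xi$ it is constant, by the real change of variables $\theta_j\mapsto\theta_j+\I\xi\chi(\theta_j)$. Its values at $\xi=0$ and $\xi=1$ thus agree. By \eqref{localfactor} and \eqref{gain}, the left side of \eqref{moment} is at most
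\begin{equation}\label{aftershift}
\|\mathcal J_1\|_{L^2}\,(C/\lambda)^k\prod_xk_x!\prod_iA_{x_i}\ell_i^{-(1-\epsilon)\tau}.
\end{equation}

\subsection*{Step 3: the cost of the translation}
Let $\mathcal K_\chi(\theta,\theta')=\delta^2/(4\sin^2\frac u2)$, which equals $\chi'(\theta)^2$ on the diagonal. We have $|Q_1|^2=1+\sinh^2\frac\delta2/\sin^2\frac u2$ and $\|\chi\|_\infty\le C(\log n)/n$. For large $n$ this gives
\[
\log|\mathcal J_1|\le(1+\epsilon)\frac{\beta'}4\sum_{j,l}\mathcal K_\chi(\theta_j,\theta_l).
\]
Now $4\mathcal K_\chi=\delta^2+(\delta\cot\frac u2)^2$. Both $\delta$ and $\delta\cot\frac u2$ are obtained from the corresponding expressions for $\chi^0$ by convolution with $\mathcal P_r$ in each variable; for the second, use the identity preceding \eqref{ward}. By Jensen's inequality and symmetry,
\[
\sum_{j,l}\mathcal K_\chi(\theta_j,\theta_l)\le\frac1{4\pi^2}\iint\mathcal K_{\chi^0}N_r(\theta)N_r(\theta')\,d\theta\,d\theta'\le\int w_0\,(N_r/n)^2\,d\theta,
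\]
where $w_0(\theta)=\frac{n^2}{4\pi^2}\int\mathcal K_{\chi^0}(\theta,\theta')\,d\theta'$. Douglas' formula gives $\int w_0=n^2|\chi^0|_{1/2}^2$, and \eqref{loglip} gives $w_0\le Cn$ with $C$ independent of $L$. By \eqref{herglotz},
\[
(N_r/n)^2\le1+\epsilon+\frac{8\Lambda_r^2}{\epsilon L^2}.
\]
If $L$ is large enough, we can apply \eqref{local} with $w=Cw_0/(\epsilon L^2)\le cn/L$, and we get
\begin{equation}\label{cost}
\|\mathcal J_1\|_{L^2}\le\exp\Big((1+\epsilon)^3\frac{\beta'}4\,n^2|\chi^0|_{1/2}^2\Big).
\end{equation}

It remains to compute $|\chi^0|_{1/2}$. Up to a phase, the $j$th Fourier coefficient of $\chi_i$, $j\ge1$, is
\[
\frac1{\pi j}\int_{j/n}^{j\ell_i/n}\frac{\sin t}t\,dt.
\]
This is $O(\ell_i/n)$ for $j\le n/\ell_i$, it is $O(n/j^2)$ for $j\ge n$, and in between it equals $\frac1{2j}\big(1+O(\frac n{j\ell_i}+\frac jn)\big)$. Hence $|\chi_i|_{1/2}^2=\frac12\log\ell_i+O(1)$.

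Since $\int\chi_i\le2\ell_i/n$, Douglas' formula bounds the $H^{1/2}$ inner product of two different nonzero functions $\chi_i,\chi_{i'}$ by $C\ell_i\ell_{i'}/|x_i-x_{i'}|^2$. The corresponding open arcs of radius $\ell_{i'}/2$ about $x_{i'}$ in $\R/n\Z$ are disjoint. Each lies at distance comparable to $|x_i-x_{i'}|\ge\ell_i$ from $x_i$. Comparison with an integral gives $\sum_{i'\ne i}\ell_{i'}/|x_i-x_{i'}|^2\le C/\ell_i$, where the sum is over nonzero $\chi_{i'}$. Therefore
\[
n^2|\chi^0|_{1/2}^2\le\frac{\tau^2}{(1-\epsilon)^2}\Big(\frac12\sum_i\log\ell_i+Ck\Big).
\]
Together with \eqref{eps}, \eqref{aftershift} and \eqref{cost}, this proves \eqref{moment}.

\subsection*{Step 4: summation}
Let $k$ be even. Sum \eqref{moment} over all signs and indices. A multiset of indices has $k!/\prod k_x!$ orderings, so
\[
\E_nS(f)^k\le k!\,(C/\lambda)^k\sum_{0\le x_1\le\dots\le x_k<n}\ \prod_iA_{x_i}\ell_i^{-\sigma}.
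\]
Order the $k$ cyclic gaps between consecutive points by length, breaking ties by index. Let $\pi(i)=i\pm1$ modulo $k$ be the neighbour of $i$ across the smaller of its two gaps. Then $\ell_i^{-\sigma}=\varkappa(x_i-x_{\pi(i)})$, where $\varkappa(x)=\max(1,|x|)^{-\sigma}$ and $\|\varkappa\|_{\ell^2}\le C\Sigma_n$. There are at most $2^k$ maps $\pi$, and all their cycles have length two.

Fix $\pi$ and drop all restrictions on the $x_i$. Sum successively over the leaves of the graph of $\pi$, and finally over its two-cycles, using
\[
\sum_xA_x\varkappa(x-y)\le\|A\|_{\ell^2}\|\varkappa\|_{\ell^2},\qquad\sum_{x,y}A_xA_y\varkappa(x-y)^2\le\|A\|_{\ell^2}^2\|\varkappa\|_{\ell^2}^2.
\]
By \eqref{Ax} we obtain $\E_nS(f)^k\le k!\,(C\Sigma_n|f|_{1/2}/\lambda)^k$ for all even $k$. This proves Proposition \ref{prop:high}, and completes the proof of Theorem \ref{thm:main}. \qed

\section{Proofs of Theorems \ref{thm:nec} and \ref{thm:fail}}\label{sect6}
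Let $g$ be real, and let $\mathcal H$ be the analytic function in $|z|>1$, vanishing at infinity, whose real part is the Poisson integral of $g_\phi-a_0/2$. For distinct $z_1,\dots,z_n\in\T$ and $u\in\D$ put
\[
\Psi(u)=\prod_{j<l}\left(\frac{\phi(z_j/u)-\phi(z_l/u)}{(z_j-z_l)/u}\right)^{\beta/2}\prod_j\phi'(z_j/u)^{1/2}e^{\mathcal H(z_j/u)/2},\qquad\Psi(0)=1.
\]
By \eqref{Xi}, $|\Psi(\rho)|^2=e^{\Xi(W^\rho)}$, and rotating $u$ amounts to rotating the points $z_j$. Since $\gamma$ is rectifiable, $\phi'$ is in the Hardy space $H^1$ of the exterior disc. Thus $\Psi$ is a product of bounded functions, Hardy space functions and outer functions, so it belongs to the Smirnov class. By Smirnov's theorem it is in the Hardy space $H^2$ whenever its boundary values are square integrable. Write $\Psi=\sum\Psi_du^d$. Parseval's formula and the rotation invariance of the ensemble give
\begin{equation}\label{parseval}
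R_n=\sum_{d\ge0}\E_n|\Psi_d|^2\ge\sum_{d\ge0}\rho^{2d}\,\E_n|\Psi_d|^2=\E_ne^{\Xi(W^\rho)}.
\end{equation}
For $\beta=2$ and $g=0$ this monotonicity in $\rho$ was found in \cite{Jo2}.

\begin{proof}[Proof of Theorem \ref{thm:nec}]
Let $A=\liminf R_n$. By \eqref{parseval}, convergence in distribution and Fatou's lemma, $\E e^{\Xi(G^\rho)}\le A$ for all $\rho<1$. Since $\|B^\rho\|\le\rho^2$, formula \eqref{gauss} applies with $t=1$. Both of its factors are at least $1$, and $0<I+K^\rho\le2I$. Hence
\[
\|B^\rho\|^2\le1-A^{-2},\qquad\|B^\rho\|_{HS}^2\le2\log A,\qquad\|\mathbf g_\beta^\rho\|^2\le\beta\log A.
\]
Letting $\rho\to1$ shows that $\gamma$ is a Weil-Petersson quasicircle and that $\mathbf g_\beta\in\ell^2$. Since then $\sum k|d_k|^2<\infty$, we conclude that $g_\phi\in H^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fail}]
We first show that
\begin{equation}\label{bragg}
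n^{-2s}\,\E_n|p_n|^2\to\infty.
\end{equation}
For $\beta=4$ this follows from the known formula for the circular symplectic ensemble, see \cite{JM},
\[
\E_n|p_n|^2=\frac n2+\frac n4\sum_{j=1}^n\frac1{j-1/2}.
\]
For $\beta>4$, the recursion \eqref{szego} gives $\E q_{k+1}=z(1-\E|\alpha_k|^2)\E q_k$. Therefore
\[
\E[\bar\eta W]=\E q_{n-1}=z^n\prod_{k=1}^{n-1}\frac k{k+2/\beta}.
\]
The coefficient of $z^n$ in $W$ is $p_n/n$, so $\E_n|p_n|^2\ge cn^{2-4/\beta}$, and \eqref{bragg} follows.

(a) Take $g=\sum_{i\ge1}v_i\cos n_i\theta$, where $v_i=\pm2^{-i}n_i^{-s}$ and $n_1<n_2<\dots$. This function is continuous and lies in $H^s$. For $n=n_i$ we have $\Psi_n=\frac12v_ip_n+\tilde\Psi$, where $\tilde\Psi$ involves only $v_1,\dots,v_{i-1}$. By \eqref{bragg} we can choose $n_i$ so large that $|v_i|\,\|p_n\|_{L^2}\ge2i$. For one of the two signs of $v_i$ we then have $\|\Psi_n\|_{L^2}\ge i$. Choosing $n_i$ and the signs inductively, we get $R_{n_i}\ge i^2$ from \eqref{parseval}.

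(b) Take $\phi(z)=z+\sum_{i\ge1}v_iz^{1-n_i}$, where $v_i=\pm2^{-i-1}n_i^{-1-s}$ and $2\le n_1<n_2<\dots$. Since $\sum n_i|v_i|\le1/2$, the map $\phi$ is bi-Lipschitz and $C^1$ on $|z|\ge1$, with $|\phi'-1|\le1/2$. Also $\phi'\in H^s$ on $\T$, and hence $\log\phi'\in H^s$. So $\gamma=\phi(\T)$ is a $C^1$ Weil-Petersson quasicircle.

For $k+\ell=n=n_i$, the coefficient $a_{k\ell}$ equals $v_i$ plus a polynomial in $v_1,\dots,v_{i-1}$. Grunsky coefficients with $k+\ell<n$ involve only $v_1,\dots,v_{i-1}$. Consequently $\Psi_n=\frac12v_i\mathcal L_n+\tilde\Psi$, with $\tilde\Psi$ as in (a) and, by \eqref{ward},
\[
\mathcal L_n=-\frac\beta2\sum_{k+\ell=n}p_kp_\ell-\Big(1-\frac\beta2\Big)(n-1)p_n=\Big(1+\frac\beta2(n-1)\Big)p_n-\I\,\mathcal D[e^{-\I n\theta}].
\]
By Lemma \ref{lem:change} the last term has $L^2$ norm $O(n^{3/2})$. Since $s\ge1/2$, \eqref{bragg} gives $n^{-1-s}\|\mathcal L_n\|_{L^2}\to\infty$. We now choose $n_i$ and the signs as in (a).
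\end{proof}

\end{document}
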